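\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\de}{\partial}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Real}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp H\"older and gradient estimates]{Sharp H\"older and gradient estimates for complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the solution of the complex $k$-Hessian equation $\sigma_k=f$ on a compact Hermitian manifold has $2/k$ more derivatives than $f^{1/k}$, in the H\"older--Zygmund scale below order two. No lower bound for $f$ is needed, the dependence on $f$ is explicit, and the gain $2/k$ is optimal. In particular, the gradient is controlled by the $C^\alpha$ norm of $f^{1/k}$ when $\alpha>1-2/k$, and in general it is not when $\alpha<1-2/k$. For positive continuous $f$, we obtain $C^{1,\mu}$ estimates for every $\mu<1$.
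\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(X,\omega)$ is a compact connected Hermitian manifold of complex dimension $n$, and $2\le k\le n$. Given a real $(1,1)$-form $B$, we write $\sigma_j(B)$ for the $j$-th elementary symmetric function of its eigenvalues relative to $\omega$, and $B\in\Gamma_k$ if $\sigma_1(B),\dots,\sigma_k(B)>0$. Our subject is the complex Hessian equation
\begin{equation}\label{CHE}
\begin{cases}
\ \sigma_k(\omega_\vp)=f,\\
\ \omega_\vp:=\omega+\ddbar\vp\in\Gamma_k,\\
\ \sup_X\vp=0,
\end{cases}
\end{equation}
where $f$ is smooth and positive. We look for estimates which remain valid as $\inf_Xf\to0$.

On K\"ahler manifolds, the case $k=n$ is the equation solved by Yau \cite{Yau78}, and a direct gradient estimate for it was given by B\l ocki \cite{Blocki09}. For general $k$, Dinew--Ko\l odziej \cite{DK17} bounded the gradient in terms of $\|f^{1/k}\|_{C^2}$ by combining a Liouville theorem with the second order estimate of Hou--Ma--Wu \cite{HMW10}. Sz\'ekelyhidi \cite{Sze18} extended this approach to Hermitian manifolds. Chu--Liu recently made the K\"ahler estimate quantitative. Here and below we fix
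\[
\frac nk<p<\infty,\qquad \gamma:=\frac{np}{kp-n}.
\]

\begin{theorem}[Chu--Liu \cite{CL26}]\label{CL}
If $\omega$ is K\"ahler, then smooth solutions of \eqref{CHE} satisfy
\[
\sup_X|\de\vp|^2\le\exp\big(e^{C(1+\|f\|_{L^p})^{2\gamma}}\big)+\|f\|_{L^\infty}+\sup_X|\de f^{1/k}|^2+\sup_X|\de\bar\de f^{1/k}|+1
\]
with $C=C(p,k,X,\omega)$.
\end{theorem}

Guo--Song \cite{GS26} then showed, on Hermitian manifolds and for a large class of operators, that a Lipschitz bound for $f^{1/k}$ is enough. Their constant comes from a compactness argument. This leaves the question of how much regularity of $f^{1/k}$ the gradient estimate really requires. We find the threshold exponent by proving an estimate of Schauder type.

For $0<\beta<2$, let $\Lambda^\beta$ be the H\"older--Zygmund space. It equals $C^{0,\beta}$ if $\beta<1$ and $C^{1,\beta-1}$ if $\beta>1$, and functions in $\Lambda^1$ are log-Lipschitz. By $\|\cdot\|_{C^\alpha}$ we mean the supremum norm if $\alpha=0$, the $C^{0,\alpha}$ norm if $0<\alpha\le1$, and the $C^{1,\alpha-1}$ norm if $1<\alpha<2$.

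\begin{theorem}\label{main}
Let $\vp$ be a smooth solution of \eqref{CHE} on a compact Hermitian manifold, and let $0\le\alpha<2-2/k$. Then
\begin{equation}\label{Schauder}
\|\vp\|_{\Lambda^{\alpha+2/k}}\le e^{C(1+\|f\|_{L^p})^{2\gamma}}\big(1+\|f^{1/k}\|_{C^\alpha}\big)
\end{equation}
with $C=C(\alpha,p,k,X,\omega)$. If moreover $\alpha>1-2/k$, then
\begin{equation}\label{gradient}
\sup_X|\de\vp|\le e^{C(1+\|f\|_{L^p})^{2\gamma}}\big(1+\|f^{1/k}\|_{C^\alpha}\big)^{\frac{k}{k\alpha+2}}.
\end{equation}
\end{theorem}

In particular, one exponential and the terms $\|f\|_{L^\infty}$ and $|\de\bar\de f^{1/k}|$ can be removed from Theorem \ref{CL}, together with the K\"ahler assumption.

\begin{corollary}\label{cor}
Smooth solutions of \eqref{CHE} satisfy
\[
\sup_X|\de\vp|^2\le e^{C(1+\|f\|_{L^p})^{2\gamma}}+\sup_X|\de f^{1/k}|^2
\]
with $C=C(p,k,X,\omega)$.
\end{corollary}

Neither the gain $2/k$ nor the threshold $1-2/k$ can be improved.

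\begin{theorem}\label{sharp}
Let $2\le k\le n$, $\alpha\ge0$ and $\alpha+2/k<\beta'<2$. On a flat torus of dimension $n$ there are smooth solutions $(\vp_j,f_j)$ of \eqref{CHE} such that $\|f_j^{1/k}\|_{C^\alpha}$ is bounded and $\|\vp_j\|_{\Lambda^{\beta'}}\to\infty$. If $\alpha<1-2/k$, they can be chosen with $\sup_X|\de\vp_j|\to\infty$.
\end{theorem}

The proof of Theorem \ref{main} tolerates small multiplicative oscillations of $f$. As a result it also covers positive right-hand sides with an arbitrary modulus of continuity.

\begin{theorem}\label{continuous}
For each $\mu\in(0,1)$ there is $\ve=\ve(\mu,k,X,\omega)>0$ with the following property. Let $\vp$ be a smooth solution of \eqref{CHE}, and suppose that for some $r>0$ we have $|\log f(x)-\log f(y)|\le\ve$ whenever $\dist(x,y)\le r$. Then
\[
\|\vp\|_{C^{1,\mu}}\le C(\mu,r,\|f\|_{L^\infty},k,X,\omega).
\]
\end{theorem}

We now describe the proof. We never differentiate the equation. Instead we maximize a weighted quotient of
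\[
s=t\vp(y)+(1-t)\vp(z)-\vp(x)
\]
by $d^{\alpha+2/k}$, where $d=|y-z|$ and $x$ is close to $ty+(1-t)z$. At the maximum, up to harmless terms, $\omega_\vp(x)$ exceeds an average of unitary transforms of $\omega_\vp(y)$ and $\omega_\vp(z)$ by a form $P$. Moving the three points together gives $P\ge s\omega$. Moving them independently along their line gives $\sigma_1(P)\ge cs/d^2$. Hence $\sigma_k^{1/k}(P)\ge csd^{-2/k}$. By concavity, this quantity is bounded by the oscillation of $f^{1/k}$ over the three points.

Several ingredients are due to others. Tripling of variables with a penalized midpoint goes back to Ishii--Lions \cite{IL90}. Hung--Liu--Trudinger \cite{HLT26} used a three-point function with a sliding middle point for the real $\sigma_2$ and Monge--Amp\`ere equations with positive Dini data. Our weight contains the square of the difference between $\vp$ and a nearby admissible function, which is the device of Guo--Song \cite{GS26}. We produce that function by the logarithmic sup-convolution of Chu--Liu \cite{CL26}, which builds on Cheng--Xu \cite{CX24}. The rotation in Step 3 of Section \ref{sec:three} is a finite difference counterpart of the use of third order terms in \cite{HMW10}, in the spirit of Krylov's quasiderivatives.

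Let us also compare our results with other recent ones. For bounded $f$, Xu \cite{Xu26} proved H\"older estimates with every exponent below $2/(n+1)$. For $k=n$ and K\"ahler $\omega$, every exponent below $2/n$ was reached in \cite{Holder26}. Both papers treat $L^p$ densities as well. The case $\alpha=0$ of Theorem \ref{main} gives the optimal space $\Lambda^{2/k}$ for bounded $f$ and every $k$, endpoint included. At the other end of the scale, Dinew--Pli\'s--Zhang \cite{DPZ19} bounded $\Delta\vp$ in the K\"ahler case when $f^{1/(k-1)}\in C^{1,1}$. In the nondegenerate case, $C^{2,\alpha}$ estimates in terms of $\|\log f\|_{C^\alpha}$ were obtained by Li--Wang--Zheng \cite{LWZ26}, Xu \cite{Xu26b} and Jin--Liu--Zhang \cite{JLZ26}. These depend on $\inf_Xf$, as they must by Theorem \ref{sharp}. For $k=n$, Chen--Cheng \cite{CC22} proved a gradient estimate for positive $f$ under a square-Dini condition, which Theorem \ref{continuous} removes.

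Two points are left open. At $\alpha=1-2/k$ we obtain a $\Lambda^1$ bound, and we do not know whether a Lipschitz bound holds. We also make no claim that the exponential factor in \eqref{Schauder} is optimal.

Section \ref{sec:prelim} fixes notation and gives the stability and zeroth order estimates. Section \ref{sec:approx} constructs the nearby admissible function, and Section \ref{sec:three} contains the three-point argument. The positive results are deduced in Section \ref{sec:proof}, and Theorem \ref{sharp} is proved in Section \ref{sec:sharp}. A lemma on second differences is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Fix $\alpha\in[0,2-2/k)$ and set
\[
\beta:=\alpha+2/k\in(0,2),\qquad F:=\sigma_k^{1/k},\qquad h:=f^{1/k},\qquad \Delta:=g^{i\bar j}\de_i\de_{\bar j}.
\]
Fix also $\nu\in(\beta/2,\min\{\beta,1\})$ and $m\in(\beta/\nu,2)$, so that $m>\max\{\beta,1\}$. A constant is \emph{uniform} if it depends only on $\alpha,p,k$ and $(X,\omega)$. The letters $C,c$ denote positive uniform constants.

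Choose finitely many holomorphic charts, each identified with a neighborhood of $\overline{B_5}\subset\mathbb C^n$, such that the balls $B_{1/2}$ cover $X$ and $\omega\le\ddbar|z|^2$ in each chart. We identify a real $(1,1)$-form $B$ with the Hermitian form $B(v)=B_{i\bar j}v^i\overline{v^j}$, and write $|v|_x^2=g_{i\bar j}(x)v^i\overline{v^j}$. If $|v|_x^2=v^*H_xv$, then $U(x,y):=H_y^{-1/2}H_x^{1/2}$ is smooth in $(x,y)$ and
\begin{equation}\label{U}
U(x,x)=I,\qquad |U(x,y)v|_y=|v|_x.
\end{equation}

Put $\delta^2_\xi u(x):=u(x+\xi)+u(x-\xi)-2u(x)$ and
\[
\|u\|_{\Lambda^\beta}:=\|u\|_{L^\infty}+\max_{\text{charts}}\ \sup_{|x|\le1,\ 0<|\xi|\le1}|\xi|^{-\beta}|\delta^2_\xi u(x)|.
\]
We use the standard interpolation inequalities
\begin{equation}\label{interp}
\|u\|_{C^\nu}\le C\|u\|_{L^\infty}^{1-\nu/\beta}\|u\|_{\Lambda^\beta}^{\nu/\beta},\qquad
\sup_X|\de u|\le C\|u\|_{L^\infty}^{1-1/\beta}\|u\|_{\Lambda^\beta}^{1/\beta},
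\end{equation}
the second one for $\beta>1$. By the next lemma, proved in Appendix \ref{app}, we only need upper bounds for second differences.

\begin{lemma}\label{onesided}
Let $u\in C^\infty(X)$ satisfy $\Delta u\ge-n$, and let $L\ge0$. Suppose that in every chart $\delta^2_\xi u(x)\le L|\xi|^\beta$ for $|x|\le2$ and $|\xi|\le1/2$. Then $\|u\|_{\Lambda^\beta}\le C(L+\|u\|_{L^\infty}+1)$.
\end{lemma}

\subsection{Algebraic inequalities}
The cone $\Gamma_k$ is convex and stable under adding nonnegative forms, and $\sigma_k$ vanishes on its boundary. Since $F$ is concave and homogeneous of degree one,
\begin{equation}\label{super}
F(B+B')\ge F(B)+F(B')\qquad\text{for }B,B'\in\overline{\Gamma_k}.
\end{equation}
The following facts are also known; see for instance \cite[Lemma 2.1]{JLZ26}.

\begin{lemma}\label{algebra}
If $B\in\Gamma_k$ and $P\ge0$, then $|B|\le\sigma_1(B)$ and
\[
\sigma_k(B+P)\ge\Big(1+\frac{\sigma_1(P)}{n\sigma_1(B)}\Big)\sigma_k(B).
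\]
\end{lemma}

\begin{proof}
The first claim follows from $|B|^2=\sigma_1^2-2\sigma_2$ and $k\ge2$. Choose $P_0\ge0$ of rank one and trace one with $P\ge n^{-1}\sigma_1(P)P_0$. The function $t\mapsto\sigma_k(B+tP_0)$ is affine. It vanishes at some $t_0\in[-\sigma_1(B),0)$, where the line leaves $\Gamma_k$. Hence it equals $(1+t/|t_0|)\sigma_k(B)$, and the second claim follows.
\end{proof}

\subsection{Stability estimate}
A \emph{lower support} of a function $v$ at $x$ is a smooth function $\ti v$ with $\ti v\le v$ near $x$ and $\ti v(x)=v(x)$. The next lemma is a version of the stability estimates in \cite{CX24,CL26}. As in \cite[Section 5]{CL26}, we use the local auxiliary equation of Guo--Phong \cite{GP24}. Set $\gamma_0:=\frac{2n-1}{2nk\gamma}$.

\begin{lemma}\label{stability}
Let $0<\tau\le1/2$ and $v\in C(X)$. Suppose that at every point $v$ has a lower support $\ti v$ with $(1+\tau/2)\omega+\ddbar\ti v\in\Gamma_k$ at that point. Put $u:=(1-\tau)v-\vp$ and $\Omega:=\{u>\max_Xu-\tau\}$. Then
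\[
\tau\le C\|f\|_{L^p}^{1/k}\Vol(\Omega)^{\gamma_0}.
\]
\end{lemma}

\begin{proof}
Since $0<\gamma_0<\frac1{k\gamma}=\frac1n-\frac1{kp}$, there is $p_0\in(1,kp/n)$ with $\frac1{np_0}-\frac1{kp}=\gamma_0$. Translating one of our charts, take a coordinate ball $\{|z|<1\}$ centered at a maximum point of $u$. Choose a uniform $c_0\in(0,1/2)$ with $c_0\ddbar|z|^2\le\omega/2$ on it. Let $\chi\in C_c^\infty(\Omega)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $\{u\ge\max u-\tau/2\}$.

For $\ve>0$, by \cite{CKNS85} there is a smooth strictly plurisubharmonic $\phi\le0$ on the closed ball, vanishing on the boundary, with $(\ddbar\phi)^n=(\chi f^{n/k}+\ve)\omega^n$. Ko\l odziej's estimate \cite{Kol96} gives
\begin{equation}\label{Kol}
\|\phi\|_{L^\infty}\le C\|\chi f^{n/k}+\ve\|_{L^{p_0}}^{1/n}.
\end{equation}
Suppose that $\|\phi\|_{L^\infty}<c_0\tau$. Then $u+\phi-c_0\tau|z|^2$ has an interior maximum, at which $u>\max u-c_0\tau$ and so $\chi=1$. There, with $\ti v$ the lower support,
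\[
\omega_\vp\ge\Big(1-\frac\tau2\Big)\omega+(1-\tau)\ddbar\ti v+\ddbar\phi
\ge(1-\tau)\Big[\Big(1+\frac\tau2\Big)\omega+\ddbar\ti v\Big]+\ddbar\phi.
\]
By \eqref{super} and Maclaurin's inequality, $h\ge F(\ddbar\phi)\ge(f^{n/k}+\ve)^{1/n}>h$, a contradiction. Thus $c_0\tau\le\|\phi\|_{L^\infty}$. Now let $\ve\to0$ in \eqref{Kol} and apply H\"older's inequality.
\end{proof}

\subsection{Zeroth order estimate}
The conditions $\Delta\vp>-n$ and $\sup_X\vp=0$ give the standard bound
\begin{equation}\label{W11}
\|\vp\|_{W^{1,1}}\le C.
\end{equation}
Indeed, the weak Harnack inequality \cite[Theorem 8.18]{GT} bounds $\|\vp\|_{L^1}$. Integrating $\Delta\vp+n>0$ then bounds $\|\Delta\vp\|_{L^1}$, and Green's representation bounds $\|\de\vp\|_{L^1}$.

Apply Lemma \ref{stability} with $v=0$ and $\tau=1/2$. By Sobolev's inequality and \eqref{W11}, we have $(\|\vp\|_{L^\infty}-\frac12)\Vol(\Omega)^{\frac{2n-1}{2n}}\le C$. Hence $\|\vp\|_{L^\infty}\le\frac12+C\|f\|_{L^p}^\gamma$. We fix a uniform $C_0$ such that
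\begin{equation}\label{K}
\|\vp\|_{L^\infty}+1\le K:=C_0(1+\|f\|_{L^p})^\gamma.
\end{equation}

\section{Lipschitz approximation}\label{sec:approx}

This section adapts the logarithmic sup-convolution of \cite[Section 3]{CL26} to Hermitian metrics. We need it at one fixed accuracy only, and this is what saves an exponential.

\begin{proposition}\label{approx}
For each $\eta\in(0,1)$ there is a function $\psi$ on $X$ such that
\begin{enumerate}
\item[(i)] $0<\psi-\vp\le\eta$ and $\Lip\psi\le e^{CK^2/\eta}$;
\item[(ii)] at every point, $\psi$ has a lower support $\ti\psi$ with $\frac32\omega+\ddbar\ti\psi\in\Gamma_k$ at that point.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau:=\eta/(8K)$. For small $a,r\in(0,1)$ to be chosen, put $\rho:=re^{-K/(2a)}$ and
\[
v(x):=\max_{y\in X}\Big\{\vp(y)-a\log\big(1+\rho^{-2}\dist(x,y)^2\big)\Big\}.
\]
Then $\vp\le v\le0$ and $\Lip v\le a/\rho$. By \eqref{K}, every maximizer $y$ satisfies $\dist(x,y)\le r$.

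Fix $x$, a chart with $x\in B_{1/2}$, and a maximizer $y$. Define
\[
\Phi(x'):=y+U(x,y)(x'-x),\qquad \varrho(x'):=\dist(x',\Phi(x'))^2.
\]
The function $\dist(x',x'+\xi)^2$ is smooth for small $\xi$ and vanishes to second order on $\{\xi=0\}$. The affine map $\xi(x')=\Phi(x')-x'$ satisfies $|\xi(x)|+|\nabla\xi|\le C\dist(x,y)$. The chain rule therefore gives $\ddbar\varrho\le C_1\varrho\,\omega$ at $x$, with $C_1\ge1$ uniform.

Now $\ti v:=\vp\circ\Phi-a\log(1+\rho^{-2}\varrho)$ is a lower support of $v$ at $x$. By concavity of the logarithm and \eqref{U},
\[
(1+C_1a)\omega+\ddbar\ti v\ge\Phi^*\omega_\vp\in\Gamma_k\qquad\text{at }x.
\]
We take $a:=\tau/(2C_1)$, so that Lemma \ref{stability} applies to $v$.

The local maximum principle \cite[Theorem 9.20]{GT}, applied to $\vp-\vp(x)$, gives
\[
v(x)-\vp(x)\le\sup_{\dist(x,y)\le r}\vp(y)-\vp(x)\le Cr^{-2n}\int_{|\xi|\le Cr}|\vp(x+\xi)-\vp(x)|\,d\xi+Cr^2.
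\]
Integrating in $x$ and using \eqref{W11}, we get $\|v-\vp\|_{L^1}\le Cr$.

Suppose that $\max(v-\vp)>\eta/2$. In the notation of Lemma \ref{stability} we have $\max u>\eta/2$, and on $\Omega$,
\[
v-\vp=u+\tau v\ge\eta/2-\tau-\tau K\ge\eta/4.
\]
So $\Vol(\Omega)\le Cr/\eta$, and $\tau\le C\|f\|_{L^p}^{1/k}(r/\eta)^{\gamma_0}$. This is false if $r=c(\eta/K)^C$ with suitable uniform $c,C$. For this $r$ we have $0\le v-\vp\le\eta/2$ and $a/\rho\le e^{CK^2/\eta}$. Take $\psi:=v+\eta/2$.
\end{proof}

\section{Second difference estimate}\label{sec:three}

All our positive results follow from the next theorem. When $\alpha=0$, we read $\dist^\alpha$ as $1$.

\begin{theorem}\label{three}
There is a uniform $\ve_0\in(0,1)$ with the following property. If $\vp$ is a smooth solution of \eqref{CHE} and, for some $N\ge0$,
\begin{equation}\label{H}
h(x)\le(1+\ve_0)h(y)+N\dist(x,y)^\alpha\qquad\text{for all }x,y\in X,
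\end{equation}
then $\|\vp\|_{\Lambda^\beta}\le e^{CK^2}(1+N)$.
\end{theorem}

\subsection{A superharmonic profile}
For $a_1,a_2\ge0$, not both zero, write
\[
a_1+a_2+\sqrt{-1}\,\frac{a_1-a_2}{\sqrt3}=Re^{\sqrt{-1}\vartheta},\qquad|\vartheta|\le\frac\pi6,
\]
and define
\[
\Theta(a_1,a_2):=R^{1+\beta}\cos\big((2+\beta/2)\vartheta\big),\qquad\theta(t):=\Theta(t,1-t).
\]
The function $\Theta$ is symmetric and homogeneous of degree $1+\beta$. Since $2+\beta/2<3$, the function $\theta$ is smooth and positive on $[0,1]$.

\begin{lemma}\label{profile}
Let $d>0$ and $0<t<1$. For $r=(r_0,r_1,r_2)\in\mathbb R^3$ put $a_1=td+r_0-r_2$ and $a_2=(1-t)d+r_1-r_0$. Then, at $r=0$,
\[
|\nabla_r\Theta|\le Cd^{-1}\Theta,\qquad\Delta_r\Theta\le-cd^{-2}\Theta.
\]
\end{lemma}

\begin{proof}
The first bound follows from homogeneity. The $r$-gradients of $a_1+a_2$ and $(a_1-a_2)/\sqrt3$ are orthogonal and have length $\sqrt2$. Hence
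\[
\Delta_r\Theta=2\big((1+\beta)^2-(2+\beta/2)^2\big)R^{-2}\Theta.
\]
The coefficient is negative because $\beta<2$, and $R^2\le4d^2/3$.
\end{proof}

\subsection{The test function}
Let $A\ge1$ and $\delta\in(0,1/8)$ be constants to be chosen. Until the last line of the proof of Theorem \ref{three}, the constants $C,c$, including those implied by $O(\cdot)$, are \emph{independent of $A$ and $\delta$}. Take $\psi$ from Proposition \ref{approx} with $\eta=\delta/A$, and set
\[
q:=\psi-\vp,\qquad W:=A\vp-4A^2q^2,\qquad E:=e^{AK}+A\Lip\psi.
\]
Since $0<Aq\le\delta$, we have
\begin{equation}\label{W}
-AK\le W\le0,\qquad -1\le W-A\psi\le0.
\end{equation}

In each chart, a \emph{configuration} is a quadruple $(x,\xi,t,w)$ with $x,\xi,w\in\mathbb C^n$ and
\[
|x|\le2,\qquad0<|\xi|\le1,\qquad0\le t\le1,\qquad|w|\le|\xi|_x^m.
\]
It determines the points $y:=x+w+(1-t)\xi$ and $z:=x+w-t\xi$ of $\overline{B_4}$. Conversely, $\xi=y-z$ and $w=ty+(1-t)z-x$. Define
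\begin{align*}
D&:=t\vp(y)+(1-t)\vp(z)-\vp(x),\qquad\Pi:=|w|^2|\xi|_x^{-2m},\\
G&:=\log\theta(t)+\beta\log|\xi|_x+\Pi+|x|^2+W(x).
\end{align*}
Let $L\ge0$ be the supremum of $De^{-G}$ over all charts and configurations. Since $\vp$ is smooth and $\beta<m<2$, the quantity $De^{-G}$ tends to zero uniformly as $\xi\to0$. So $L$ is finite, and it is attained if it is positive. Taking $t=1/2$ and $w=0$, and using Lemma \ref{onesided}, we obtain
\begin{equation}\label{norm}
\|\vp\|_{C^\nu}\le C\|\vp\|_{\Lambda^\beta}\le C(L+K).
\end{equation}

\subsection{Proof of Theorem \ref{three}}
We shall choose uniform $A$, $\delta$, and then a uniform $C_*\ge1$, such that
\begin{equation}\label{goal}
L\ge E^{C_*}\quad\Longrightarrow\quad L\le CEN.
\end{equation}
Assume that $L\ge E^{C_*}$. Let $(x,\xi,t,w)$ be a maximizing configuration, and at it set
\[
s:=D>0,\qquad d:=|\xi|_x,\qquad e:=\xi/d,\qquad M:=s/d^2.
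\]
From $s=L\exp G$, \eqref{W} and \eqref{K},
\begin{equation}\label{size}
cE^{-1}Ld^\beta\le s\le K\le E.
\end{equation}
In particular $d^\beta\le CE^{2-C_*}$.

We write $o(1)$ for any quantity bounded in absolute value by $CE^Cd^c$. Only finitely many such quantities occur, and $E\ge2$. By choosing $C_*$ last, we can therefore make all of them smaller than any prescribed uniform constant. Note that $A\cdot o(1)=o(1)$, and that $1/M=o(1)$ by \eqref{size}.

\medskip
\noindent{\bf Step 1.} {\it We have}
\begin{equation}\label{interior}
\Pi=o(1),\quad|x|\le1,\quad c\le t\le1-c,\quad As\le2\delta,\quad A|\vp(y)-\vp(z)|\le2\delta.
\end{equation}

Write $D_0(x,\xi,t)$ for $D(x,\xi,t,0)$. By \eqref{norm}, \eqref{size} and $m\nu>\beta$,
\[
|D_0(x,\xi,t)-s|\le CLd^{m\nu}=o(1)s.
\]
Replacing $w$ by $0$ lowers $G$ by $\Pi$. So maximality gives $(1-o(1))\exp\Pi\le1$, that is, $\Pi=o(1)$.

Next pass to a chart in which the point $x$ has coordinate $x'\in B_{1/2}$, keeping $t$ and the points $y,z$. By Taylor's formula, the new data satisfy $|\xi'|_{x'}=d+O(d^2)$ and $|w'|\le C(|w|+d^2)=o(1)d^m$. They form a configuration with the same $D$, and with $G'=G+|x'|^2-|x|^2+o(1)$. Maximality gives $G'\ge G$, and so $|x|\le1$.

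Since $D_0(x,\xi,t)\ge s/2$, we have $t>0$. With $\tau=\sqrt t$ and $x_1=x+(\tau-t)\xi$, one has the identity
\[
D_0(x,\xi,t)=\tau D_0(x_1,\xi,\tau)+D_0(x,\tau\xi,\tau).
\]
By \eqref{W}, $W(x_1)\le W(x)+1+o(1)$. The definition of $L$ now gives $s/2\le Cs(\tau+\tau^\beta)$, so $t\ge c$. The symmetry $(\xi,t)\mapsto(-\xi,1-t)$ gives $1-t\ge c$.

Finally, $A\vp=A\psi-Aq$ oscillates by at most $\delta+o(1)$ on $\{x,y,z\}$. This proves \eqref{interior}.

\medskip
The maximizing configuration is thus interior. Replace $\psi$ by its lower support $\ti\psi$ at $x$, and keep the notation $q,W,G$. Near $x$ this does not decrease $W$, because $0<\ti\psi-\vp\le\psi-\vp$. So $D\le L\exp G$ still holds nearby, with equality at our configuration, and $G$ is now smooth. Along any smooth path through the configuration,
\begin{equation}\label{max}
D'=sG',\qquad D''\le s\big(G''+(G')^2\big).
\end{equation}
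Put
\[
A_0:=8A^2q(x)\in(0,A],\qquad A_1:=A+A_0,\qquad\Xi:=\big(\tfrac32\omega+\ddbar\ti\psi\big)(x)\in\Gamma_k.
\]
At $x$ we have $A|\nabla\ti\psi|\le CE$, and the coordinate derivatives of $W$ satisfy
\begin{equation}\label{dW}
\nabla W=A\nabla\ti\psi-A_1\nabla q,\qquad
\nabla^2W\le A_1\nabla^2\vp-A_0\nabla^2\ti\psi-2A_1^2\,\nabla q\otimes\nabla q.
\end{equation}
Here we used $8A^2\ge2A_1^2$. Let $\ip\cdot\cdot$ be the Hermitian product given by $\omega(x)$, linear in the first variable. Let $\Delta_0:=g^{i\bar j}(x)\de_i\de_{\bar j}$ be the Laplacian with coefficients frozen at $x$.

\medskip
\noindent{\bf Step 2.} {\it Derivatives of $\vp$ at $y$ and $z$.}
\medskip

Let $l_y=\de\vp(y)$ and $l_z=\de\vp(z)$, regarded as complex linear forms on $\mathbb C^n$. The first order conditions in $w$ and in $\xi$ give
\[
|tl_y+(1-t)l_z|\le Csd^{-m},\qquad
t(1-t)(l_y-l_z)=\Big(\frac\beta2-m\Pi\Big)\frac sd\ip\cdot e.
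\]
By Step 1 and $m>1$, it follows that
\begin{equation}\label{first}
|l_y|+|l_z|\le Csd^{-m},\qquad l_y-l_z=c_1\frac sd\ip\cdot e\quad\text{with }c_1\ge\beta.
\end{equation}
The second order condition in $\xi$ gives
\[
t(1-t)^2\Delta_0\vp(y)+t^2(1-t)\Delta_0\vp(z)\le CM.
\]
Since $|\omega_\vp|\le\sigma_1(\omega_\vp)$, we have $\Delta_0\vp=(1+O(d))\sigma_1(\omega_\vp)+O(1)$ at $y$ and at $z$. Therefore
\begin{equation}\label{ends}
0<\sigma_1(\omega_\vp)\le CM,\qquad\Delta_0\vp=\sigma_1(\omega_\vp)+o(1)M\qquad\text{at $y$ and at $z$}.
\end{equation}

\medskip
We now define the form $P$ from the introduction. Let $b\in\mathbb C^n$ and the linear map $S$ be given by
\[
\ip vb=-\frac{2A}\beta\,\de\ti\psi(x)(v),\qquad Sv:=\ip vb\,e-\ip ve\,b.
\]
Then $|b|\le CE$, and $S$ is skew-Hermitian. Hence
\[
U_y:=U(x,y)\exp\big((1-t)d\,S\big),\qquad U_z:=U(x,z)\exp(-td\,S)
\]
are isometries from $|\cdot|_x$ to $|\cdot|_y$ and to $|\cdot|_z$. Taylor expansion, with $t(y-x)+(1-t)(z-x)=w$, shows that
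\begin{equation}\label{expand}
\begin{gathered}
|U_y-I|+|U_z-I|\le CEd,\qquad U_y-U_z=d\,(S+O(1)),\\
|tU_y+(1-t)U_z-I|\le C(|w|+E^2d^2)=o(1)d^m.
\end{gathered}
\end{equation}
Define forms at $x$ by
\[
B:=t\,U_y^*\omega_\vp(y)+(1-t)\,U_z^*\omega_\vp(z),\qquad
P:=(1+sA_1)\omega_\vp(x)-B-sA_0\Xi,
\]
where the star denotes pullback. Pullback by an isometry preserves eigenvalues. So \eqref{super} and \eqref{ends} give
\begin{equation}\label{B}
B\in\Gamma_k,\qquad F(B)\ge h_*:=\min\{h(y),h(z)\},\qquad\sigma_1(B)\le CM.
\end{equation}

\medskip
\noindent{\bf Step 3.} {\it If $A$ is large, then $P\ge s\omega$.}
\medskip

Fix $v$ with $|v|_x=1$, and put $\ell:=E^3d\ip ve$ and $\kappa:=1+E|\ip ve|$. For small $\zeta\in\mathbb C$ consider the variation
\[
x(\zeta)=x+\zeta v,\quad y(\zeta)=y+\zeta U_yv,\quad z(\zeta)=z+\zeta U_zv,\quad t(\zeta)=t+2\Real(\ell\zeta).
\]
All derivatives below are taken at $\zeta=0$. By \eqref{max},
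\begin{equation}\label{cmax}
D_{\zeta\bar\zeta}\le s\big(G_{\zeta\bar\zeta}+|G_\zeta|^2\big).
\end{equation}

Since $U_y,U_z$ are isometries, the contributions of $\omega$ at the three points cancel, and
\[
D_{\zeta\bar\zeta}=(B-\omega_\vp(x))(v)+2\Real\big[\bar\ell\,\big(l_y(U_yv)-l_z(U_zv)\big)\big].
\]
By \eqref{first} and \eqref{expand}, $l_y(U_yv)-l_z(U_zv)=c_1sd^{-1}\ip ve+O(Esd^{1-m})$. As $m<2$, we get
\begin{equation}\label{Dzz}
D_{\zeta\bar\zeta}\ge(B-\omega_\vp(x))(v)+2\beta E^3s|\ip ve|^2-o(1)s.
\end{equation}

We turn to $G$. Put $\lambda=\ip vb$. By \eqref{expand}, $(U_y-U_z)v=d\,(\lambda e+v')$ with $|v'|\le C\kappa$. Thus
\[
\xi(\zeta)=d\,(1+\lambda\zeta)\,e(\zeta),\qquad e(\zeta):=e+\frac{\zeta}{1+\lambda\zeta}v'.
\]
The function $\log|1+\lambda\zeta|$ is harmonic. The curve $(x(\zeta),e(\zeta))$ is holomorphic and has speed at most $C\kappa$ at $0$. The function $(x,e)\mapsto\log|e|_x$ has bounded derivatives near unit vectors. Hence $\Sigma(\zeta):=\log|\xi(\zeta)|_{x(\zeta)}$ satisfies
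\begin{equation}\label{Sigma}
\beta\Sigma_\zeta=\frac{\beta\lambda}2+O(\kappa)=-A\,\de\ti\psi(v)+O(\kappa),\qquad\Sigma_{\zeta\bar\zeta}=O(\kappa^2).
\end{equation}
Next,
\[
w(\zeta)=w+\zeta\big(tU_y+(1-t)U_z-I\big)v+2\Real(\ell\zeta)\,\xi(\zeta).
\]
By Step 1, \eqref{expand} and $|\ell|\le E^3d$, this function and its first two derivatives are $o(1)d^m$ at $0$. Together with \eqref{Sigma}, this shows that $\Pi_\zeta$ and $\Pi_{\zeta\bar\zeta}$ are $o(1)$. The derivatives of $\log\theta(t(\zeta))$ are $o(1)$, and those of $|x(\zeta)|^2$ are $O(1)$.

In $G_\zeta$, the terms $A\,\de\ti\psi(v)$ from \eqref{dW} and \eqref{Sigma} cancel. We obtain
\begin{align*}
G_\zeta&=-A_1\de q(v)+O(\kappa),\\
G_{\zeta\bar\zeta}&\le\big(A_1\ddbar\vp-A_0\ddbar\ti\psi\big)(v)-2A_1^2|\de q(v)|^2+C\kappa^2.
\end{align*}
Since $A_1-\frac32A_0\ge A/2$, it follows that
\begin{equation}\label{Gzz}
G_{\zeta\bar\zeta}+|G_\zeta|^2\le\big(A_1\omega_\vp(x)-A_0\Xi\big)(v)-\frac A2+C+CE^2|\ip ve|^2.
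\end{equation}
Combining \eqref{cmax}, \eqref{Dzz} and \eqref{Gzz},
\[
s^{-1}P(v)\ge\frac A2-C+(2\beta E-C)E^2|\ip ve|^2.
\]
Recall that $E\ge A$ and that $C$ does not depend on $A$. We fix a uniform $A$ so large that the right-hand side is at least $1$.

\medskip
\noindent{\bf Step 4.} {\it If $\delta$ is small, then $\sigma_1(P)\ge cM$.}
\medskip

Let $e_1=e,e_2,\dots,e_{2n}$ be a real orthonormal basis for $\Real\ip\cdot\cdot$. In this step, subscripts on $\vp,\ti\psi,q$ denote derivatives in these directions. Set
\[
I_j:=t\vp_{jj}(y)+(1-t)\vp_{jj}(z)-(1+sA_1)\vp_{jj}(x)+sA_0\ti\psi_{jj}(x).
\]
We have $\sum_j\de_{e_j}^2=4\Delta_0$ and $sA_0\le sA_1\le4\delta$. So \eqref{ends} gives
\begin{equation}\label{trace}
\sum_{j=1}^{2n}I_j=-4\sigma_1(P)+o(1)M.
\end{equation}

For $j\ge2$, move $x$ in the direction $e_j$ with $\xi,t,w$ fixed. By \eqref{dW},
\[
G'=-A_1q_j+O(E),\qquad G''\le A_1\vp_{jj}(x)-A_0\ti\psi_{jj}(x)-2A_1^2q_j^2+C.
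\]
Then \eqref{max} gives $I_j\le CE^2s=o(1)M$.

For $j=1$, move the three points independently to $x+r_0e$, $y+r_1e$ and $z+r_2e$. With $a_1,a_2$ as in Lemma \ref{profile}, replace $t$ by $a_1/(a_1+a_2)$. Then $\xi$ becomes $(a_1+a_2)e$, and $w$ is unchanged. Multiplying $D\le L\exp G$ by $a_1+a_2$ gives
\begin{equation}\label{line}
a_1\vp(y+r_1e)+a_2\vp(z+r_2e)-(a_1+a_2)\vp(x+r_0e)\le L\,\Theta(a_1,a_2)\exp\widehat G,
\end{equation}
where
\[
\widehat G:=\beta\log|e|_{x+r_0e}+\Pi+|x+r_0e|^2+W(x+r_0e).
\]
Both sides of \eqref{line} equal $sd$ at $r=0$. There, by $\Pi=o(1)$ and \eqref{dW},
\[
\nabla_r\widehat G=(-A_1q_1,0,0)+\frac{o(1)}d,\qquad
\Delta_r\widehat G\le A_1\vp_{11}(x)-A_0\ti\psi_{11}(x)+\frac{o(1)}{d^2}.
\]
Equating the $r_0$-derivatives of the two sides of \eqref{line}, we find
\[
\vp(y)-\vp(z)-d\,(\ti\psi_1-q_1)=O(s)-sdA_1q_1.
\]
Hence $(1+sA_1)d|q_1|\le|\vp(y)-\vp(z)|+Cs+d|\ti\psi_1|$. By \eqref{interior}, $Ad|q_1|\le C\delta$, and so $|\nabla_r\widehat G|\le C\delta/d$.

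Now apply $\Delta_r$ to \eqref{line} at $r=0$. The coefficients $a_1$, $a_2$ and $a_1+a_2$ are affine, and they do not depend on $r_1$, $r_2$ and $r_0$ respectively. So no first derivatives of $\vp$ appear on the left. Dividing by $d$, we get
\[
t\vp_{11}(y)+(1-t)\vp_{11}(z)-\vp_{11}(x)
\le s\Big(\frac{\Delta_r\Theta+2\nabla_r\Theta\cdot\nabla_r\widehat G}\Theta+|\nabla_r\widehat G|^2+\Delta_r\widehat G\Big).
\]
By Lemma \ref{profile}, $I_1\le(-c+C\delta+o(1))M$. For all sufficiently small $\delta$, \eqref{trace} then yields $\sigma_1(P)\ge cM$, with $c$ independent of $\delta$.

\medskip
\noindent{\bf Step 5.} {\it Use of the equation.}
\medskip

By Steps 3 and 4, all eigenvalues of $P$ are at least $s$, and the largest is at least $cM$. Thus
\[
F(P/2)\ge c\,(s^{k-1}M)^{1/k}=c\,sd^{-2/k}.
\]
By Step 4, \eqref{B} and Lemma \ref{algebra}, $F(B+P/2)\ge(1+c_*)h_*$, where $c_*>0$ is uniform and independent of $\delta$. Apply \eqref{super} to
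\[
(1+sA_1)\omega_\vp(x)=(B+P/2)+P/2+sA_0\Xi.
\]
Since $sA_1\le4\delta$, the equation $F(\omega_\vp)=h$ gives
\[
(1+4\delta)h(x)\ge(1+c_*)h_*+c\,sd^{-2/k}.
\]
Fix $\delta$ so small that Step 4 applies and $(1+4\delta)(1+\delta)\le1+c_*$. Set $\ve_0:=\delta$, and then fix $C_*$. By \eqref{H}, $h(x)\le(1+\delta)h_*+CNd^\alpha$. Therefore
\[
s\le CNd^{\alpha+2/k}=CNd^\beta,
\]
and \eqref{size} gives $L\le CEN$. This proves \eqref{goal}.

In all cases, then, $L\le E^{C_*}+CEN$. Now that $A$ and $\delta$ are uniform, Proposition \ref{approx} gives $E\le\exp(CK^2)$, and the theorem follows from \eqref{norm}.\qed

\section{Proofs of Theorems \ref{main} and \ref{continuous}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
We check \eqref{H} with $N=C\|h\|_{C^\alpha}$. This is clear if $\alpha\le1$. If $\alpha>1$, then for every $y\in X$ and $\xi\in T_yX$,
\[
|h(\exp_y\xi)-h(y)-dh_y(\xi)|\le C\|h\|_{C^\alpha}|\xi|^\alpha.
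\]
Applying this to $-\xi/\ve_0$ and using $h>0$, we get $dh_y(\xi)\le\ve_0h(y)+C\|h\|_{C^\alpha}|\xi|^\alpha$. Applying it again, to a vector $\xi$ with $\exp_y\xi=x$ and $|\xi|=\dist(x,y)$, we get \eqref{H}.

Theorem \ref{three} and \eqref{K} now give \eqref{Schauder}. If $\alpha>1-2/k$, then $\beta>1$, and \eqref{gradient} follows from \eqref{interp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\alpha=1-1/k$. Since $\inf_Xh\le C\|f\|_{L^p}^{1/k}$, we have $\|h\|_{C^\alpha}\le C(\|f\|_{L^p}^{1/k}+\sup_X|\de h|)$. So \eqref{gradient} gives
\[
\sup_X|\de\vp|^2\le e^{CK^2}\Big(1+\sup_X|\de h|^2\Big)^{\frac k{k+1}},
\]
and Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{continuous}]
Take $\alpha=1+\mu-2/k$, $p=n$ and $\ve=k\log(1+\ve_0)$. Then $h(x)\le(1+\ve_0)h(y)$ whenever $\dist(x,y)\le r$. Hence \eqref{H} holds with $N=r^{-\alpha}\|f\|_{L^\infty}^{1/k}$, and Theorem \ref{three} applies.
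\end{proof}

\section{Sharpness of the exponents}\label{sec:sharp}

The examples concentrate along a hypersurface on which $\omega_\vp$ is almost zero. The same mechanism underlies the counterexamples of Wang \cite{Wang95}, Pli\'s \cite{Plis05} and Dinew--Pli\'s--Zhang \cite{DPZ19}.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $X=\mathbb C^n/(4\mathbb Z+4\sqrt{-1}\mathbb Z)^n$ and $\omega=\ddbar|z|^2$. Fix $\ve\in(0,1)$ with $\beta+\ve<\beta'$. Let $r>0$ be small and $s:=r^\beta\le1/2$. In this proof, constants are independent of $r$.

Choose a smooth $4$-periodic function $\zeta_0\ge0$ which vanishes on $[-1,1]$ and for which $\zeta_0^{2k}$ has mean $1$. Let $\phi$ be a periodic solution of $1+\phi''/4=\zeta_0^{2k}$, and put $u_0:=\sum_j\phi(\Real z_j)$. The form $\omega_s:=\omega+(1-s)\ddbar u_0$ equals $s\omega$ on the unit ball $B_1$. Its eigenvalues
\[
\lambda_j=(1-s)\zeta_0^{2k}(\Real z_j)+s
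\]
are bounded and satisfy $|\nabla^i\lambda_j|\le C\lambda_j^{1-i/(2k)}$ for $i=1,2$. The same inequalities then hold for each product of $k$ eigenvalues, and so for $\sigma_k(\omega_s)$. By the chain rule, $h_0:=F(\omega_s)$ is bounded in $C^2$.

Take $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. On $B_1$ put
\begin{gather*}
\varrho:=(|z_1|^2+r^2)^{1/2},\qquad V:=\varrho^\ve,\\
H:=\omega+a\ddbar(\zeta^2V),\qquad H_0(v):=|v|^2+\zeta^2\varrho^{\ve-2}|v_1|^2.
\end{gather*}
We have $V_{1\bar1}\ge\frac{\ve^2}4\varrho^{\ve-2}$ and $|\nabla^iV|\le C\varrho^{\ve-i}$ for $i\le4$. The cross term of $\ddbar(\zeta^2V)(v)$ is bounded in absolute value by
\[
C\zeta\varrho^{\ve-1}|v_1||v|\le\tfrac12\zeta^2V_{1\bar1}|v_1|^2+C|v|^2.
\]
So we can fix $a>0$, independent of $r$, such that $H\ge cH_0$.

Next, for $i=0,1,2$, every $i$-th order coordinate derivative of $H$ satisfies
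\begin{equation}\label{slow}
|(\nabla^iH)(v)|\le Cr^{-i}\big(\zeta^2\varrho^{\ve-2}|v_1|^2+\zeta\varrho^{\ve-1}|v_1||v|+|v|^2\big)\le Cr^{-i}H_0(v).
\end{equation}
The three terms account for zero, one, and at least two derivatives falling on $\zeta^2$. The product $H^k\wedge\omega^{n-k}$ is multilinear, and it is monotone in each factor on nonnegative forms. Thus \eqref{slow} and $H\ge cH_0$ give $|\nabla^i\sigma_k(H)|\le Cr^{-i}\sigma_k(H)$ and $\sigma_k(H)\le C\sigma_k(H_0)\le Cr^{-2}$. It follows that
\[
|\nabla^iF(H)|\le Cr^{-i-2/k}\qquad\text{for }i=0,1,2.
\]

Let $\vp_r$ be $(1-s)u_0+as\zeta^2V$ minus its supremum. Then $\omega_{\vp_r}$ equals $sH$ on $B_1$ and $\omega_s$ elsewhere, so it is positive. Put $f_r:=\sigma_k(\omega_{\vp_r})$. The function $f_r^{1/k}-h_0=s(F(H)-F(\omega))$ is supported in $B_1$, and its derivatives of order $i\le2$ are bounded by $Csr^{-i-2/k}=Cr^{\alpha-i}$. By interpolation, $\|f_r^{1/k}\|_{C^\alpha}\le C$.

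On the other hand, for $\xi=(r,0,\dots,0)$ and small $r$,
\[
\delta^2_\xi\vp_r(0)=2a(2^{\ve/2}-1)r^{\beta+\ve}+O(r^2)\ge cr^{\beta+\ve}.
\]
Hence $\|\vp_r\|_{\Lambda^{\beta'}}\to\infty$ as $r\to0$. If $\alpha<1-2/k$, we may also require $\beta+\ve<1$, and then $\sup_X|\de\vp_r|\ge cr^{\beta+\ve-1}\to\infty$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{onesided}}\label{app}

Set $L':=L+\|u\|_{C^\nu}+1$, and fix a chart and $x\in\overline{B_2}$. Choose a smooth kernel $\chi(\xi)=\chi_0(|\xi|_x^2)\ge0$ of integral one, supported in $\{|\xi|_x\le2\}$, with uniformly bounded derivatives and with $\chi\ge c$ on $\{|\xi|\le1\}$. Put $\ti\chi(\xi):=\frac12\int_{|\xi|_x^2}^\infty\chi_0\ge0$. For $r$ at most a small uniform $r_0$, define
\[
I(r):=\int\chi(\xi)\big(u(x+r\xi)-u(x)\big)\,d\xi=\frac12\int\chi(\xi)\,\delta^2_{r\xi}u(x)\,d\xi.
\]
With $\Delta_0=g^{i\bar j}(x)\de_i\de_{\bar j}$, integration by parts gives
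\[
I'(r)=4r\int\ti\chi(\xi)\,(\Delta_0u)(x+r\xi)\,d\xi.
\]
We have $\Delta_0u\ge-n+(\Delta_0-\Delta)(u-u(x))$. The coefficients $g^{i\bar j}(x)-g^{i\bar j}(x+r\xi)$ are $O(r)$ in $C^2$ as functions of $\xi$. Two more integrations by parts therefore give
\[
I'(r)\ge-Cr-Cr^\nu\|u\|_{C^\nu}.
\]
Since $I(0)=0$ and $1+\nu>\beta$, we get $I(r)\ge-CL'r^\beta$. Combined with the assumed upper bound for $\delta^2_{r\xi}u(x)$, this yields
\[
\int_{|\xi|\le1}|\delta^2_{r\xi}u(x)|\,d\xi\le CL'r^\beta\qquad\text{for }|x|\le2,\ r\le r_0.
\]

Let $u_r$ be the mollification of $u$ at scale $r$ by a fixed even kernel $\rho\in C_c^\infty(B_1)$. Then
\[
u_r-u=\frac12\int\rho(\xi)\,\delta^2_{r\xi}u\,d\xi,\qquad
\nabla^2u_r=\frac1{2r^2}\int\nabla^2\rho(\xi)\,\delta^2_{r\xi}u\,d\xi.
\]
So $|u_r-u|+r^2|\nabla^2u_r|\le CL'r^\beta$ on $\overline{B_2}$. Taking $r=|\xi|$, we obtain $|\delta^2_\xi u(x)|\le CL'|\xi|^\beta$ for $|x|\le1$ and $|\xi|\le r_0$. For $r_0\le|\xi|\le1$ this bound is trivial. Thus $\|u\|_{\Lambda^\beta}\le C(L+\|u\|_{C^\nu}+1)$. The lemma now follows from \eqref{interp} and Young's inequality.\qed

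\end{document}
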